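\documentclass[11pt,letterpaper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
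\newcommand{\FF}{\mathbb F}
\newcommand{\Om}{\mathcal O}
\newcommand{\HGM}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Rank three Frey motives and the generalized Fermat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Golfieri Madriaga and Pacetti used hypergeometric motives of rank two to
carry out the first steps of Darmon's program for the equation
$Ax^q+By^p+Cz^r=0$. We carry out the remaining steps for every pair of
distinct primes $q\ge5$, $r\ge3$ and a large set of coefficients. There
is an integer $M=M(q,r)$ such that, if $M\mid B$ and $A$ is not a $q$-th
power, then for almost all $C$ the equation has no primitive solution
once the prime $p$ is large. The new tool is a Frey motive of rank
three, which satisfies an Eisenstein congruence at $q$.
\end{abstract}

\maketitle

\section{Introduction}

Fix non-zero pairwise coprime integers $A,B,C$ and two distinct odd
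primes $q,r$. This article is about the \emph{generalized Fermat
equation}
\begin{equation}\label{eq:GFE}
Ax^q+By^p+Cz^r=0,
\end{equation}
in which the exponent $p$ is allowed to vary.

\begin{definition*}
An integral solution $(\alpha,\beta,\gamma)$ of \eqref{eq:GFE} is
primitive if $A\alpha$, $B\beta$ and $C\gamma$ are pairwise coprime.
\end{definition*}

For square-free coefficients this is the same as asking that
$\gcd(\alpha,\beta,\gamma)=1$. Darmon and Granville \cite{DG} proved
that each exponent $p\ge3$ contributes finitely many primitive
solutions. The ABC conjecture predicts much more.

\begin{conjecture}
If $p$ is large enough, every primitive solution of \eqref{eq:GFE} has
$|\beta|\le1$.
\end{conjecture}

Congruences cannot prove such a statement. For a prime $p\ne q,r$ there
are primitive solutions in every $\Z_\ell$: two of the coefficients are
units, and the corresponding terms can be made to cancel because their
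exponents are coprime.

\vspace{3pt}
\noindent{\bf The modular method}.
\vspace{1pt}

Darmon's program \cite{Darmon} is a plan of attack in four steps.
\begin{enumerate}[(I)]
\item Attach to a solution a motive whose mod $p$ representation has
little ramification.
\item Prove that the motive is modular.
\item Prove that the mod $p$ representation is irreducible, and lower
the level.
\item Show that no form of the lowered level comes from a solution.
\end{enumerate}
For the exponents $(q,p,r)$, Golfieri Madriaga and Pacetti \cite{GP}
accomplish step (I) with the hypergeometric motive
\[
\mathfrak h_4^+=\HGM\big((\tfrac1r,-\tfrac1r),(\tfrac1q,-\tfrac1q)\,|\,t_0\big),
\qquad t_0=-\frac{A\alpha^q}{C\gamma^r},
\]
which is defined over $K=\Q(\zeta_q)^+\Q(\zeta_r)^+$. They prove that it
is modular when $q\mid\alpha$ and $r\mid\gamma$. Mocanu, Pacetti and
Villagra Torcomian \cite{MPV} have recently removed these divisibility
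conditions, up to finitely many exceptions, and this settles step (II).
Irreducibility is left open in \cite{GP}, and step (IV) is given there
as an algorithm to be run on each space of Hilbert newforms. The
Diophantine results we know of for distinct odd $q,r$ concern particular
pairs, such as $(5,3)$ in \cite{PV}. For the case where one exponent is
$2$, see \cite{CKV}.

We aim at an argument for step (IV) which works for all $q$ and $r$ and
computes no modular form. The case $\beta=1$ suggests what to look for:
then $B/A$ is a $q$-th power modulo every prime dividing $C$, and this
fails for almost all $C$. We would like the lowered form to remember the
Kummer character of $A\alpha^q/B\beta^p$. To arrange this we use a second
Frey motive, of rank three, namely the twist by a Kummer character of
$\sqrt[q]{t_0}$ of
\[
\HGM\big((\tfrac1q,\tfrac1q+\tfrac1r,\tfrac1q-\tfrac1r),(1,1,1)\,|\,1-t_0\big).
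\]
It is defined over the CM field $L=K(\zeta_q)$. Its $q$-adic
representation is reducible modulo $(1-\zeta_q)^2$, and up to a fixed
twist the one-dimensional constituent is the character we want. We show
that this reducibility survives level lowering modulo $p$. The outcome
is a non-trivial character which is unramified outside $qrAB$ and in
which too many primes dividing $C$ split.

\vspace{2pt}

Here is the plan of the article. Section~\ref{section:HGM} describes the
two motives and the Eisenstein congruence. Section~\ref{section:modularity}
proves the automorphy statements we need, by a chain of congruences as in
\cite{Darmon99} and \cite{GP}. As in \cite{MPV}, we first enlarge the
denominators of the parameters by an auxiliary prime.
Section~\ref{section:GFE} contains step (III) for both motives. In rank
two the result is as follows; its irreducibility argument is the one of
\cite{BCDF}.

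\begin{mainthm}\label{thm:A}
Suppose that $AC$ has a prime factor different from $q$ and $r$. There
is a finite set of Hilbert newforms over $K$, of parallel weight two and
unramified outside $qrABC$, with the following property. For every large
prime $p$ and every primitive solution of \eqref{eq:GFE} with
$|\beta|>1$, the mod $p$ representations of $\mathfrak h_4^+$ are
absolutely irreducible and, up to a fixed twist, arise from forms of
this set.
\end{mainthm}

Section~\ref{section:elimination} contains step (IV) and the proof of
our main result.

\begin{mainthm}\label{thm:B}
Let $q\ge5$ and $r\ge3$ be distinct primes. There is a positive integer
$M$, depending only on $q$ and $r$, with the following property. Let
$A,B$ be coprime non-zero integers such that $A$ is not a $q$-th power.
Then for every $C$ prime to $AB$ outside a set of density zero, and
every prime $p$ which is large in terms of $q,r,A,B,C$, equation
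\eqref{eq:GFE} has no primitive solution with $M\mid B\beta^p$.

In particular, if $M\mid B$, it has no primitive solution at all.
\end{mainthm}

Every unordered pair of distinct odd primes is covered. The condition on
$C$ is that it have a prime factor, with exponent prime to $r$, in each
of finitely many Chebotarev classes (Definition~\ref{defi:admissible}).
It fails for $O(X/(\log X)^\delta)$ integers up to $X$, for some
$\delta>0$.

One would like to take $M=1$, and we do not prove this. The integer $M$
enters only through the automorphy of the rank three motive, and it is
ineffective because we use Faltings' theorem. The method says nothing
about $A=B=C=1$, where the solutions with $\alpha\beta\gamma=0$ obstruct
the last two steps.

\section{A guide to the motives of rank two and three}
\label{section:HGM}

We write $\Gal_F$ for the absolute Galois group of $F$ and $\eps$ for
the cyclotomic character. Frobenius elements are geometric, and
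$\eps^{-1}$ has Hodge--Tate weight $1$. Complex numbers are viewed
$\ell$-adically through an isomorphism
$\iota:\overline{\Q}_\ell\simeq\CC$. Let
$U=\mathbb P^1\setminus\{0,1,\infty\}$, with coordinate $u$.

\subsection{Monodromy representations}
Let $n\in\{2,3\}$, let $a,b$ be roots of unity, and let $N$ be the least
common multiple of their orders. Put
\[
Q_2(X)=(X-b)(X-b^{-1}),\qquad Q_3(X)=(X-1)Q_2(X),
\]
and assume that $Q_n(a)\ne0$. Let $T$ be the module of polynomials of
degree less than $n$ over $\Z[\zeta_N]$. Define automorphisms
$M_0,M_1,M_\infty$ of $T$ as follows: $M_0$ is multiplication by $X$
modulo $(X-1)^n$, the map $(aM_\infty)^{-1}$ is multiplication by $X$
modulo $Q_n(aX)$, and $M_0M_1M_\infty=1$. Then
\begin{itemize}
\item $M_0$ is unipotent with a single Jordan block;
\item $M_1-a$ has rank one, and the remaining eigenvalue of $M_1$ is
$a^{1-n}$;
\item $M_\infty$ has characteristic polynomial $Q_n$.
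\end{itemize}
Over any field in which $Q_n(a)\neq0$, this triple is absolutely
irreducible and is determined up to conjugation by these properties.
This is Levelt's theorem \cite[\S3]{BH}, whose proof is valid in every
characteristic.

The triple defines an $\ell$-adic representation of
$\pi_1(U_{\overline\Q})$. By rigidity, its class is fixed by the
absolute Galois group of $F_n$, where
\[
F_2=\Q(a+a^{-1},b+b^{-1}),\qquad F_3=\Q(a,b+b^{-1}).
\]
Split $\pi_1(U_{F_n})$ by the tangential base point at $0$. Each element
of $\Gal_{F_n}$ then gives an intertwining operator, unique up to a
scalar, which preserves the line fixed by $M_0$. We scale it to act
trivially on this line, and obtain a representation $\HGM_n(a,b)$ of
$\pi_1(U_{F_n})$. Since $\Gal_{F_n}$ acts on the loop around $0$ through
$\eps$, it acts on the tangential fibre by triangular matrices with
diagonal
\begin{equation}\label{eq:diagonal}
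1,\ \eps^{-1},\ \dots,\ \eps^{1-n}.
\end{equation}
The normalized extension is unique, also modulo $\ell$. This gives the
next lemma.

\begin{lemma}\label{lemma:rigidity}
\begin{enumerate}
\item Suppose that $a/a'$ and $b/b'$ have $\ell$-power order and that
$Q_n(a)$ is an $\ell$-adic unit. Then $\HGM_n(a,b)$ and $\HGM_n(a',b')$
have isomorphic reductions over a common field of definition.
\item $\Sym^2\HGM_2(\sqrt{-1},b)\simeq\HGM_3(-1,b^2)$.
\item The conjugate of $\HGM_3(a,b)$ by complex conjugation is
$\HGM_3(a,b)^\vee\otimes\eps^{-2}$.
\end{enumerate}
\end{lemma}

\subsection{Specializations}
For $u\in\Q\setminus\{0,1\}$ let $\HGM_n(a,b|u)$ denote the fibre at
$u$, a representation of $\Gal_{F_n}$. We collect its standard
properties.

\begin{proposition}\label{prop:specialization}
Let $w\nmid N\ell$ be a prime of $F_n$.
\begin{enumerate}
\item The representation $\HGM_n(a,b|u)$ is tame at $w$. A generator of
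tame inertia acts by a conjugate of $M_0^{w(u)}$, $M_1^{w(1-u)}$ or
$M_\infty^{-w(u)}$ if $u$ reduces to $0$, $1$ or $\infty$ respectively,
and trivially otherwise. In the first case the local representation is
triangular with diagonal \eqref{eq:diagonal}.
\item The characteristic polynomial of a lift of $\Frob_w$ lies in
$F_n[X]$, does not depend on $\ell$ or $\iota$, and belongs to a finite
set which does not depend on $u$. If inertia has finite image, its roots
have weight $n-1$.
\item The representation is de Rham above $\ell$, and crystalline for
almost all $\ell$. Its Hodge--Tate weights are $0,\dots,n-1$ at every
embedding.
\end{enumerate}
\end{proposition}

\begin{proof}
Over $\Q(\zeta_N)$, and up to a Kummer character and an algebraic Hecke
character, our local system is a hypergeometric sheaf. It is lisse and
tame away from $N\ell$, and it occurs in the cohomology of a family of
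abelian covers of $x_1\cdots x_n=u$; see \cite[Chapter 8]{KatzESDE} and
\cite[Chapter 8]{KatzRLS}. The first statement follows from Abhyankar's
lemma.

By \cite[Th\'eor\`eme VII.6]{Lafforgue}, the restriction of the sheaf to
characteristic $w$ is pure and has companions with the same local
representations at all points, including $0,1,\infty$. By rigidity the
companions are the sheaves $\HGM_n(a,b)$ for the other choices of
$\iota$. These depend on $\iota$ only through $F_n$, so the polynomials
have coefficients in $F_n$. Finiteness holds because the residue field
is finite and the local monodromies are quasi-unipotent.

Finally, the Hodge--Tate weights are consecutive \cite{Fedorov}, and
the determinant is $\eps^{-n(n-1)/2}$ by \eqref{eq:diagonal}.
\end{proof}

\begin{definition}
The Frey motives of ranks two and three are
$\rho_{n,u}=\HGM_n(\zeta_q,\zeta_r|u)$. They are defined over $F_2=K$
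and $F_3=L$ respectively. Whenever $n=3$ we assume that $q\ge5$.
\end{definition}

For both motives $M_1$ has order $q$ and $M_\infty$ has order $r$. By
rigidity, $\rho_{2,1-t_0}$ is $\mathfrak h_4^+$ up to a twist which does
not depend on $t_0$.

In rank three, $M_\infty$ splits the tangential fibre at $\infty$ into
three lines. The group $\Gal_L$ acts on the invariant line by a
character $J_0$, and $\Gal_{\Q(\zeta_{qr})}$ acts on the other two by
characters $J_1,J_2$. These form compatible systems, so they are
algebraic Hecke characters, and they are unramified outside $qr$. Let
$w\nmid qr\ell$ satisfy $w(u)<0$. By Abhyankar's lemma again, the
restriction of $\rho_{3,u}$ to a decomposition group at $w$ contains
$J_0$, and over $\Q(\zeta_{qr})$ it is a sum of three characters with
$r$-th powers $J_0^r,J_1^r,J_2^r$.

\subsection{The Eisenstein congruence}
Take $\ell=q$, and put $\pi=1-\zeta_q$. Let $\Om$ be the ring of
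integers of $\Q_q(\zeta_{qr})$, so that $\pi$ is a uniformizer.

\begin{proposition}\label{prop:eisenstein}
Let $g\in\pi_1(U_L)$, and let $P_n$ be its characteristic polynomial on
$\HGM_n(\zeta_q,\zeta_r)$. Then:
\begin{enumerate}
\item $P_3\equiv(X-1)P_2\pmod\pi$;
\item if $P_2\equiv(X-1)^2\pmod\pi$, then $P_3(1)\equiv0\pmod{\pi^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $n=3$ and $a=\zeta_q$, and extend the scalars of $T$ to $\Om$. We
first check that $g$ preserves $T$. Let $\phi$ be the linear form giving
the coefficient of $X^2$, whose kernel is $\ker(M_1-a)$. The forms
$\phi,\phi M_0,\phi M_0^2$ are a basis of the dual lattice, so that
lattice is spanned by the orbit of $\phi$ under geometric monodromy. As
$\zeta_q\in L$, the element $g$ conjugates $M_1$ to one of its geometric
conjugates. Hence $g$ sends $\phi$ to a multiple of an element of this
orbit, and sends $T$ to a multiple of itself. By compactness $gT=T$.

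Evaluation at $X=a^{-1}$ maps $T$ onto $\Om/\pi^2$. Since $a^{-1}$ is a
root modulo $\pi^2$ of both $(X-1)^3$ and $Q_3(aX)$, the matrices
$M_0,M_1,M_\infty$ act on this quotient by $a^{-1},a,1$. It is the
largest quotient of $T/\pi^2T$ with this property, because
$T/(M_\infty-1)T$ is cyclic. This character of the geometric group is
fixed by $\Gal_L$, so the quotient is stable under $\pi_1(U_L)$.
Therefore
\[
P_3\equiv(X-d)\,R(X)\pmod{\pi^2},
\]
where $g$ acts on the quotient by $d$, and on the kernel with
characteristic polynomial $R$.

Now reduce modulo $\pi$. Geometrically the quotient is trivial, and by
Levelt's theorem the kernel is isomorphic to the reduction of
$\HGM_2(\zeta_q,\zeta_r)$, which is irreducible. The same then holds
over $L$ up to twists by characters of $\Gal_L$. These are trivial by
\eqref{eq:diagonal}, since $\eps\equiv1$ on $\Gal_L$. So $d\equiv1$ and
$R\equiv P_2$ modulo $\pi$, and both statements follow.
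\end{proof}

\section{Modularity}
\label{section:modularity}

Let $k$ be a large integer, let $\ell_0$ be a prime factor of
$2^{2^k}+1$, and let $\eta$ be a root of unity of order $\ell_0$. The
order of $2$ modulo $\ell_0$ is $2^{k+1}$, so $\ell_0$ is large too. Put
$\zeta=\zeta_r^{(r+1)/2}$ and $\xi=(\zeta\eta)^2=\zeta_r\eta^2$.
Lemma~\ref{lemma:rigidity} gives the following chains of congruences. We
list the pairs $(a,b)$, and label each arrow by its residue
characteristic.
\begin{align}
n=2:\quad&(1,\zeta_3)\xrightarrow{\ell_0}(1,\zeta_3\eta)\xrightarrow{3}
(1,\eta)\xrightarrow{r}(1,\zeta_r\eta)\xrightarrow{q}
(\zeta_q,\zeta_r\eta)\xrightarrow{\ell_0}(\zeta_q,\zeta_r),
\label{eq:chain1}\\
n=2:\quad&(\sqrt{-1},1)\xrightarrow{\ell_0}(\sqrt{-1},\eta)
\xrightarrow{r}(\sqrt{-1},\zeta\eta),\label{eq:chain2}\\
n=3:\quad&(-1,\xi)\xrightarrow{q}(-\zeta_q,\xi)\xrightarrow{2}
(\zeta_q,\xi)\xrightarrow{\ell_0}(\zeta_q,\zeta_r).\label{eq:chain3}
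\end{align}
Let $F=\Q(\zeta_{12qr\ell_0})$. We consider the first two chains over
$F^+$ and the last one over $F$.

\subsection{Large residual image}
We use Faltings' theorem to pass from the monodromy of the family to the
image of a fibre, in the spirit of \cite{EHK}. The word \emph{adequate}
has the meaning of \cite{GHT} and \cite{Thorne}.

\begin{lemma}\label{lemma:image}
If $k$ is large enough, the following holds for all but finitely many
$u\in\Q$. For each arrow, the projective image of $\Gal_F$ in the common
residual representation at $u$ is irreducible and contains a non-abelian
simple group of order divisible by $\ell_0$. For the arrows of
\eqref{eq:chain3} the image is adequate.
\end{lemma}

\begin{proof}
Fix an arrow, with label $\ell$, and let $G$ be the projective geometric
monodromy group modulo $\ell$. It is irreducible and its order is
divisible by $\ell_0$. It is not monomial, since the order of $M_0$ is a
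power of $\ell$ which does not divide $n!$. By the classifications of
Dickson, Mitchell \cite{Mitchell} and Hartley \cite{Hartley}, $G$ lies
between a simple group $S$ and the corresponding projective linear or
unitary group. Here $S$ is $\PSL_2(\FF)$ with $\ell$ odd, $\PSL_3(\FF)$
or $\PSU_3(\FF)$. The size of $\FF$ tends to infinity with $k$.

Let $H\subset G$ be a subgroup not containing $S$, of index $m$. Then
$m\to\infty$ as $k\to\infty$. The ratios $|\chi(g)|/\chi(1)$, for
$g\ne1$ and $\chi$ a non-linear irreducible character of $G$, tend to
zero uniformly (see \cite{Gluck}, or the character tables). The
permutation character of $G/H$ has at most three linear constituents.
Hence for $k$ large every $g\neq1$ fixes at most $m/200$ points of
$G/H$, and an element of order $e$ has at most $m/e+m/200$ cycles. The
orders $e_0,e_1,e_\infty$ of the three generators satisfy
$\sum1/e_i\le41/42$, because $G$ is not solvable and $|G|>60$. So the
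genus $g_H$ of the cover attached to $H$ satisfies
\[
2g_H-2\ge m\Big(\frac1{42}-\frac3{200}\Big)>0.
\]
If the projective image at $u$ does not contain $S$, then $u$ lifts to
an $F$-point on one of finitely many curves over $F$ which are
geometrically of this form. The first statement follows from Faltings'
theorem.

Now let $n=3$. The image contains the quasi-simple cover of $S$ as a
normal subgroup of index prime to $\ell$, so it suffices to show that
this cover is adequate. For $\ell=\ell_0$ this follows from
irreducibility, as $\ell\ge2n+2$. For $\ell=q$ the group is
$\Sym^2\SL_2(\FF)$ with $\FF$ large, which is adequate by
\cite[\S9]{GHT}.

For $\ell=2$ we claim that $S$ is not unitary. Otherwise there is a $j$
such that $x\mapsto x^{-2^j}$ preserves the eigenvalues of every
element, up to a common scalar. Applying this to $M_1$ gives
$2^j\equiv-1\pmod q$. Applying it to $M_\infty$ gives
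$2^j\equiv\pm1\pmod{\ell_0}$, so $2^k\mid j$. But if $2^k>q$ then $2^j$
has odd order modulo $q$, a contradiction. So the group is $\SL_3(\FF)$
with $\FF$ large, which is adequate by \cite[\S11]{GHT}.
\end{proof}

From now on $k$ is fixed as in the lemma.

\subsection{Primes of Steinberg type}
Say that a three-dimensional $\ell$-adic representation of the Galois
group of a local field is \emph{of Steinberg type} if it is triangular
with diagonal $1,\eps^{-1},\eps^{-2}$ and its monodromy operator has
rank two. In residue characteristic $\ell$, any triangular
representation with this diagonal is ordinary, hence semistable.

In rank three, \emph{automorphic} means attached to a regular algebraic
conjugate self-dual cuspidal representation. For these we use freely
purity and local-global compatibility at all finite places
\cite{Caraiani1,Caraiani2}. We also use the analogous facts for Hilbert
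modular forms.

\begin{lemma}\label{lemma:steinberg}
There is an integer $m\geq1$ with the following property. Suppose that
$(2qr\ell_0)^m$ divides the numerator of $u$, and let $(a,b)$ be a pair
in \eqref{eq:chain3}. Then for every $\ell$ and $\iota$, the
representation $\HGM_3(a,b|u)$ is potentially of Steinberg type at every
prime $v\mid2qr\ell_0$.
\end{lemma}

\begin{proof}
First fix one prime $\ell\nmid2qr\ell_0$. Near $u=0$, the finite cover
which trivializes the system modulo $\ell$ is given by convergent
Puiseux series. It is therefore geometrically a Kummer cover of a small
punctured $v$-adic disc. Galois covers of $\ell$-power degree of such a
disc are Kummer as well. So on this disc the geometric monodromy is
generated by $M_0$, and its flag is a flag of local systems with the
constant graded pieces \eqref{eq:diagonal}. Choose $m$ so that $u$ lies
in all these discs.

The fibres at $u$ form a pure, regular, polarized, weakly compatible
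system, which is totally odd because its rank is odd. By
\cite[Theorem A]{PT}, over a finite CM extension it is a sum of cuspidal
automorphic systems. Above $v$, its Weil--Deligne representation is
therefore pure and independent of $\ell$ and $\iota$. By the first
paragraph, its semisimplification is unramified with Frobenius
eigenvalues $1,\mathrm Nv,\mathrm Nv^2$. Purity forces the monodromy
operator to have rank two. This proves the lemma for $v\nmid\ell$. For
$v\mid\ell$, the kernels of the powers of the monodromy operator have
the least slopes allowed by the Hodge--Tate weights $0,1,2$. They are
thus weakly admissible, and give the required flag.
\end{proof}

\begin{proposition}\label{prop:lifting}
Let $\ell$ be any prime, let $E$ be a CM field, and let $\rho,\rho'$ be
three-dimensional $\ell$-adic representations of $\Gal_E$ which are
unramified almost everywhere. Assume that:
\begin{enumerate}
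\item $\rho^c\simeq\rho^\vee\otimes\eps^{-2}$, and $\rho'$ is
automorphic;
\item $\overline\rho\simeq\overline{\rho}'$, and
$\overline\rho(\Gal_{E(\zeta_\ell)})$ is adequate;
\item at each finite place $v$, either both representations are
potentially of Steinberg type, or $v\nmid\ell$ and both are potentially
unramified.
\end{enumerate}
Then $\rho$ is automorphic.
\end{proposition}

\begin{proof}
Over a local field, the triangular representations with diagonal
$1,\eps^{-1},\eps^{-2}$ form an affine space. Indeed, the two entries
next to the diagonal are arbitrary cocycles, and since
$H^2(\Q_\ell(2))=0$ the corner entry exists and is unique up to a
cocycle. As $\GL_3$ is connected, any two representations of Steinberg
type lie in a family over a smooth connected affinoid curve. By
continuity the family is trivial modulo $\ell$ on an open subgroup. On
that subgroup the two representations lie on a common irreducible
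component of the lifting ring, where for $v\mid\ell$ we take the
semistable lifting ring of weights $0,1,2$. The same is true of two
unramified representations with trivial reduction. After a solvable CM
base change which preserves the residual image, we may thus assume that
$\rho$ and $\rho'$ lie on a common component at every finite place.

Under this condition, (1) and (2), Thorne's theorem
\cite[Theorem 5.1]{Thorne} says that $\rho$ is automorphic. It allows
$\ell=2$ and $\zeta_\ell\in E$, and its extra condition at $\ell=2$
concerns only even rank. It is stated for potentially crystalline
components above $\ell$, so we indicate the change needed for semistable
ones. At $v\mid\ell$, replace hyperspecial level by Iwahori level, and
the crystalline lifting ring by the semistable one. The choice of
Taylor--Wiles primes does not depend on this ring, and the patching
argument uses only three facts about it. The representations attached to
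forms of the chosen level factor through it, which is true by
\cite{Caraiani2}. It is flat, with generic fibre of pure dimension
$9+3[E_v:\Q_\ell]$, which is true by \cite[Theorem 3.3.4]{Kisin08}.
Lastly, $\rho'$ is a smooth point of the generic fibre, which is true by
\cite[Theorem 1.2.7]{Allen} because its Weil--Deligne representation is
generic. We conclude by solvable descent.
\end{proof}

\subsection{Propagating modularity}

\begin{theorem}\label{thm:modularity}
\begin{enumerate}
\item The representation $\rho_{2,u}$ is modular over $K$ for all but
finitely many $u\in\Q$.
\item There is a multiple $M$ of $2qr$, depending only on $q$ and $r$,
such that $\rho_{2,u}$ is modular over $K$ and $\rho_{3,u}$ is
automorphic over $L$ whenever $M$ divides the numerator of $u$.
\end{enumerate}
\end{theorem}

\begin{proof}
Discard the finitely many exceptions of Lemma~\ref{lemma:image}. By
rigidity, the first members of \eqref{eq:chain1} and \eqref{eq:chain2}
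are quadratic twists of the cohomology of the elliptic curves
\[
y^2+xy+\frac u{27}\,y=x^3,\qquad y^2+xy=x^3+\frac{u}{64(u-1)}\,x
\]
of \cite[\S3]{GP}. These are modular \cite{BCDT}, and remain so over the
abelian field $F^+$. Along each arrow of the two chains, $\ell$ is odd
and both representations are potentially semistable of weights $0,1$.
The residual representation is irreducible over $F^+(\zeta_\ell)$, and
its projective image has order divisible by $\ell_0>5$. Under these
conditions, one of the two representations is modular if the other is,
by \cite{Kisin09} and \cite[Th\'eor\`eme 3.2.2]{BD}. Hence the last
member of each chain is modular over $F^+$, and (1) follows by solvable
descent.

Let $M=(2qr\ell_0)^m$ with $m$ as in Lemma~\ref{lemma:steinberg}. Enlarge
$m$ so that $M$ divides the numerator of no discarded $u$. The first
member of \eqref{eq:chain3} is the symmetric square of the last member
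of \eqref{eq:chain2}, so it is automorphic over $F$ by \cite{GJ} and
base change. We apply Proposition~\ref{prop:lifting} to the three arrows
in turn. Its hypothesis (3) holds above $2qr\ell_0$ by
Lemma~\ref{lemma:steinberg}. It holds at the other primes by
Proposition~\ref{prop:specialization}(1), because $M_1$ and $M_\infty$
have finite order for all four members. So $\rho_{3,u}$ is automorphic
over $F$, and hence over $L$.
\end{proof}

\section{The generalized Fermat equation}
\label{section:GFE}

Let $(\alpha,\beta,\gamma)$ be a primitive solution of \eqref{eq:GFE}
with $\alpha\beta\gamma\ne0$, and put
\[
u=-\frac{B\beta^p}{C\gamma^r},\qquad\text{so that}\qquad
1-u=-\frac{A\alpha^q}{C\gamma^r}=t_0.
\]
In this section $\rho_n$ denotes a $p$-adic realization of $\rho_{n,u}$,
and we assume that it is automorphic. ``Large'' always means large in
terms of $q,r,A,B,C$.

\subsection{Ramification}

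\begin{proposition}\label{prop:ramification}
Let $p$ be a large prime.
\begin{enumerate}
\item The representation $\overline\rho_n$ is unramified outside
$pqrABC$.
\item Away from $p$, the conductor exponents of $\rho_n$ are at most a
constant $e=e(q,r)$.
\item Above $p$, the representation $\rho_n$ is crystalline if
$p\nmid\beta$ and ordinary if $p\mid\beta$. In both cases
$\overline\rho_n$ is Fontaine--Laffaille of weights $0,\dots,n-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
At a prime not dividing $pqrABC$, inertia acts through a power of
$M_0^p$, $M_1^q$ or $M_\infty^r$. All three are trivial modulo $p$,
which proves (1).

Away from $pqr$ the representation is tame. Above $qr$, its
Weil--Deligne representation has traces in $F_n$, so inertia acts on it
through a finite group of bounded order. The ramification breaks of such
quotients of inertia are bounded, which proves (2).

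The first sentence of (3) follows from
Proposition~\ref{prop:specialization}(1), applied with $\ell\neq p$, and
local-global compatibility. It remains to treat $\overline\rho_n$ when
$p\mid\beta$. Write $u=c\,p^{pj}$ with $c$ a $p$-adic unit. Near $0$,
and up to a constant twist, our local system is a direct factor of the
cohomology of a smooth projective family. In characteristic zero the
family has a semistable model after a Kummer base change, and this model
spreads out over all but finitely many primes. For large $p$, Faltings'
comparison theorem \cite[Theorems 2.6$'$ and 6.2]{Faltings} therefore
attaches a logarithmic Fontaine module to the mod $p$ local system. It
descends to the formal $u$-disc, because $M_0$ is unipotent. Pull it
back along $z\mapsto cz^{pj}$. The residue of the connection is
multiplied by $pj$, so it vanishes, and we get a Fontaine module without
poles on the $z$-disc. Its fibre at $z=p$ is a Fontaine--Laffaille
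module whose Galois representation is the restriction of
$\overline\rho_n$.
\end{proof}

\subsection{Admissible coefficients}
Whenever $n=3$ we assume that $A$ is prime to $2qr$ and is not a $q$-th
power, and we fix a prime $s$ with $q\nmid v_s(A)$. At a prime above
$s$, inertia acts on $\rho_3$ through a non-trivial power of $M_1$. All
three eigenvalues of such a power have order $q$.

Let $\Psi$ be the finite set of algebraic Hecke characters of $L$ with
conductor dividing $A(qr)^e$ and with Hodge--Tate weights in $[0,2r]$.
Fix $\iota$ for $\ell=2$ and for $\ell=q$. Let $\Omega$ be a finite
Galois extension of $\Q$ which contains $\zeta_{qr}$ and the following
fields:
\begin{itemize}
\item the fields cut out by the mod $2$ reductions of the characters
$\psi/J_i^r$ of $\Gal_{\Q(\zeta_{qr})}$, for $\psi\in\Psi$ and
$i=0,1,2$;
\item the field cut out by the $q$-adic realization of $J_0$ modulo
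$\pi^2$;
\item all cyclic extensions of $L$ of degree $q$ which are unramified
outside $qrAB$.
\end{itemize}
The field $\Omega$ depends on $q,r,A,B$, but not on $C$.

\begin{definition}\label{defi:admissible}
A rational prime $\ell\nmid2qr$ is useful if it is unramified in
$\Omega$ and $r\nmid v_\ell(C)$. The integer $C$ is admissible if every
conjugacy class of $\Gal(\Omega/\Q)$ is the Frobenius class of a useful
prime.
\end{definition}

If $C$ is not admissible, then in one of finitely many Chebotarev
classes no prime divides $C$ exactly once. By an upper bound sieve, this
happens for $O(X/(\log X)^\delta)$ integers with $|C|\le X$, where
$\delta=1/[\Omega:\Q]$.

\subsection{Irreducibility and lowering the level}
For the rest of the section we make the following assumption. If $n=2$,
then $AC$ has a prime factor different from $q$ and $r$. If $n=3$, then
$C$ is admissible.

\begin{theorem}\label{thm:irreducible}
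For large $p$, the restriction of $\overline\rho_n$ to
$\Gal_{F_n(\zeta_p)}$ is absolutely irreducible.
\end{theorem}

\begin{proof}
Suppose that $\overline\rho_n$ is reducible. Since $n\le3$, it has a
one-dimensional constituent $\theta$. By
Proposition~\ref{prop:ramification}, the conductor of $\theta$ away from
$p$ divides a fixed ideal $\mathfrak m$. On the units above $p$ it is a
monomial in the embeddings of $F_n$, with weights between $0$ and $2$.

This monomial is trivial modulo $p$ on the totally positive global units
congruent to $1$ modulo $\mathfrak m$. That group is finitely generated
and there are finitely many monomials, so for large $p$ the monomial is
trivial on it. It is then the infinity type of a Hecke character. After
twisting by a Teichm\"uller lift, we see that $\theta$ is the reduction
of an algebraic Hecke character $\psi$ lying in a finite set independent
of $p$. Let $w\nmid qr$ be a prime dividing $ABC$. Each value of $\psi$
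on inertia at $w$, or on a lift of $\Frob_w$, is congruent to an
eigenvalue of $\rho_n$. Both numbers lie in fixed finite sets, so they
are equal when $p$ is large.

If $n=2$, take $w\mid AC$. The eigenvalues have weight one, while
algebraic Hecke characters of the totally real field $K$ have even
weight. This is a contradiction.

Let $n=3$. Away from $qr$, the character $\psi$ is unramified at the
primes dividing $B$, and has order dividing $r$ on inertia at those
dividing $C$. Hence $\psi^r\in\Psi$. Moreover $\psi$ has order $q$ on
inertia above $s$, where the $J_i$ are unramified. So the mod $2$
reductions of the three characters $\psi^r/J_i^r$ have kernels of index
at least $q\ge5$ in $\Gal(\Omega/\Q(\zeta_{qr}))$, and some element lies
in none of these kernels. As $C$ is admissible, this element is the
Frobenius at a prime $w$ of $\Q(\zeta_{qr})$ dividing $C$. But
$w(u)<0$, so $\psi^r(\Frob_w)=J_i^r(\Frob_w)$ for some $i$. This is
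again a contradiction.

Thus $\overline\rho_n$ is absolutely irreducible. If it becomes
reducible over $F_n(\zeta_p)$, then it is invariant under twisting by a
character of order $n$ of $\Gal(F_n(\zeta_p)/F_n)$. Two of its tame
inertial characters above $p$ then have a ratio of order exactly $n$.
This ratio is a product of fundamental characters with exponents in
$[-2,2]$. For $p>7$ its $n$-th power is trivial only if all the
exponents vanish, which is impossible.
\end{proof}

\begin{theorem}\label{thm:lowering}
There is a finite set of cuspidal representations of $\GL_n$ over $F_n$,
unramified outside $qrABC$ and independent of $p$ and of the solution,
with the following property. For large $p$ it contains a member $\Pi_n$
such that $\overline{\rho}_{\Pi_n}\simeq\overline\rho_n$, and such that
$\rho_{\Pi_n}$ and $\rho_n$ are isomorphic on inertia at every prime
$w\nmid qr$ dividing $AC$. Here $\Pi_2$ is a Hilbert newform of parallel
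weight two, and $\Pi_3$ is regular algebraic and conjugate self-dual.
\end{theorem}

\begin{proof}
We prescribe local lifts of $\overline\rho_n$. At the primes dividing
$qrABC$ we take $\rho_n$ itself. Above $p$ we take a crystalline lift of
weights $0,\dots,n-1$. It exists by
Proposition~\ref{prop:ramification}(3), because Fontaine--Laffaille
lifting rings are smooth; for conjugate self-dual lifts at inert primes
see \cite[\S3.2]{LTXZZ}. Such a lift is potentially diagonalizable
\cite[Lemma 1.4.3]{BLGGT}.

By Theorem~\ref{thm:irreducible}, and since $p$ is large, there is a
global lift which lies on the prescribed local components and is
unramified elsewhere. For $n=2$ its existence and its modularity are
given by \cite[Th\'eor\`eme 3.2.2]{BD}. For $n=3$ its existence is given
by \cite[\S5]{BG}, which extends \cite[Theorem 4.3.1]{BLGGT} to primes
that do not split in $L/K$. It is automorphic by
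\cite[Theorem 4.2.1]{BLGGT}, because the automorphic lift $\rho_3$ is
ordinary or potentially diagonalizable.

Away from $p$, an automorphic representation lies on a single component
of the local lifting ring. So the new lift and $\rho_n$ agree on inertia
at the primes dividing $qrABC$ \cite[\S1.3]{BLGGT}. The weight of
$\Pi_n$ is fixed and its conductor is bounded, which leaves finitely
many possibilities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $|\beta|>1$, then $\alpha\gamma\neq0$ and the numerator of $u$ has
absolute value at least $2^p$. So for large $p$ the point $u$ is not one
of the exceptions of Theorem~\ref{thm:modularity}(1). Now apply
Theorems~\ref{thm:irreducible} and~\ref{thm:lowering} with $n=2$.
\end{proof}

\section{Eliminating automorphic forms}
\label{section:elimination}

The forms of Theorem~\ref{thm:lowering} need not be hypergeometric. At
good primes they only share characteristic polynomials with fibres of
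the family. The next lemma recovers the Eisenstein congruence from that
information. It computes a reducibility ideal in the sense of
\cite[Chapter 1]{BC}. We allow $\Om$ to be replaced by a finite
unramified extension, and write $\FF$ for its residue field.

\begin{lemma}\label{lemma:group}
Let $G\subset\GL_3(\Om)$ be a compact group whose reduction has
semisimplification $V\oplus1$. Assume that $V$ is absolutely irreducible
and that its image contains $-1$. Let $\sigma\in G$ act on $V$ by a
non-trivial unipotent matrix. Suppose that
$\det(1-g)\equiv0\pmod{\pi^2}$ for every $g\in G$ which is unipotent on
$V$. Then there are a representation $W:G\to\GL_2(\Om/\pi^2)$ lifting
$V$ and a character $\chi:G\to(\Om/\pi^2)^\times$ lifting $1$, such that
\[
\Tr g\equiv\Tr W(g)+\chi(g)\pmod{\pi^2}.
\]
If moreover $\sigma-\mu$ has rank one for some $\mu\equiv1\pmod\pi$,
then $\chi(\sigma)\equiv\mu\pmod{\pi^2}$.
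\end{lemma}

\begin{proof}
The $q^j$-th powers of an element acting on $V$ by $-1$ converge to an
involution $z\in G$. Choose a basis in which
$z=\mathrm{diag}(-1,-1,1)$, and write
\[
g=\begin{pmatrix}W(g)&b(g)\\c(g)&d(g)\end{pmatrix}
\]
in blocks of sizes $2$ and $1$. Modulo $\pi$, one of $b$ and $c$
vanishes identically, $W$ reduces to $V$, and $d$ reduces to $1$. Let
$I$ be the ideal generated by all products of an entry of some $b(g)$
and an entry of some $c(g')$. We claim that $I\subset(\pi^2)$.

Suppose that $I=(\pi)$. After rescaling the last basis vector we have
$c=\pi c'$, where neither $\overline b$ nor $\overline{c}'$ is
identically zero. Let $H$ be the kernel of $V$. For $g\in G$ and
$h\in H$,
\begin{equation}\label{eq:cocycle}
\overline b(gh)=\overline b(g)+V(g)\overline b(h),\qquad
\overline{c}'(gh)=\overline{c}'(g)+\overline{c}'(h).
\end{equation}
Take $h=g^{-1}zgz^{-1}$. Then $\overline b(gh)=-\overline b(g)$, so the
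homomorphism $\overline b|_H$ is not zero. The span of its image is
stable under $V$, so it is the whole of $\FF^2$. The same holds for
$\overline{c}'|_H$.

Now use the identity
\[
\det(1-g)=(1-d(g))\det(1-W(g))-c(g)\adj(1-W(g))\,b(g)
\]
for $g=\sigma h$ with $h\in H$. The left hand side and the first term on
the right lie in $(\pi^2)$. The matrix $\adj(1-V(\sigma))$ has rank one,
so it is the product $v\lambda$ of a non-zero column and a non-zero row.
Therefore
\[
\big(\overline{c}'(\sigma h)\,v\big)\big(\lambda\,\overline b(\sigma h)\big)=0
\qquad\text{for all }h\in H.
\]
By \eqref{eq:cocycle}, each factor is a constant plus a non-zero
homomorphism $H\to\FF$. Each therefore vanishes on at most one coset of
a subgroup of index at least $q$. Two such cosets cannot cover $H$, and
the claim follows.

Hence $W$ and $\chi=d$ are multiplicative modulo $\pi^2$. For the last
statement, some entry $(W(\sigma)-\mu)_{ij}$ is a unit, because
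$V(\sigma)\neq1$. The vanishing of the corresponding $2\times2$ minor of
$\sigma-\mu$ gives
\[
(W(\sigma)-\mu)_{ij}\,(d(\sigma)-\mu)=b(\sigma)_i\,c(\sigma)_j\in(\pi^2).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $M$ be as in Theorem~\ref{thm:modularity}. We may assume that $A$ is
prime to $M$, since otherwise no primitive solution has
$M\mid B\beta^p$. The integers which are not admissible have density
zero, so let $C$ be admissible. Suppose that for infinitely many primes
$p$ there is a primitive solution with $M\mid B\beta^p$. Neither
$A\alpha^q$ nor $B\beta^p$ is a unit, so primitivity gives
$\alpha\beta\gamma\neq0$. Let $u_p$ be the corresponding parameter. Both
Frey motives at $u_p$ are automorphic. Passing to an infinite set of
primes $p$, we may assume that the pair $(\Pi_2,\Pi_3)$ of
Theorem~\ref{thm:lowering} does not depend on $p$. Let $R_2$ and $R_3$
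be the $q$-adic representations of $\Gal_L$ attached to this pair.

\smallskip
\noindent\emph{Step 1: from $p$ to $q$.}
Fix a prime $w\nmid qrABC$ of $L$. The characteristic polynomial of
$R_n(\Frob_w)$ is congruent, modulo a prime above $p$, to that of a lift
of $\Frob_w$ on $\rho_{n,u_p}$. The second polynomial lies in a finite
set by Proposition~\ref{prop:specialization}(2). So the two are equal,
for $n=2$ and $n=3$ at once, when $p$ is large in terms of $w$. The same
proposition lets us read this equality in the $q$-adic realizations.
By Chebotarev's theorem, for every $g\in\Gal_L$ the characteristic
polynomials of $R_2(g)$ and $R_3(g)$ satisfy both conclusions of
Proposition~\ref{prop:eisenstein}. In particular
$\overline R_3^{\,\mathrm{ss}}\simeq V\oplus1$, where
$V=\overline R_2^{\,\mathrm{ss}}$.

We also see that $R_2$ and $R_3$ have traces in the completions of $K$
and $L$ respectively. A central simple algebra over a local field splits
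over an unramified extension, so we may assume that $R_3$ takes values
in $\GL_3(\Om)$.

Next let $w$ lie above a useful prime. Inertia at $w$ acts on $R_n$
through a non-trivial power of $M_\infty$, and fixes a line in $R_3$.
The eigenvalue of $\Frob_w$ on this line is congruent to $J_0(\Frob_w)$
modulo primes above infinitely many $p$. The two are therefore equal.

\smallskip
\noindent\emph{Step 2: the image of $V$.}
Some useful prime splits in $L$ and is congruent to $-1$ modulo $r$.
Above it, a generator of tame inertia has two distinct eigenvalues on
$V$, and Frobenius exchanges the two eigenlines. So $V$ is absolutely
irreducible. Consequently $R_2$ can be realized over the ring of
integers of the completion of $K$.

Let $\sigma$ lift a generator of tame inertia at a prime above $s$. The
eigenvalues of $R_2(\sigma)$ are two mutually inverse primitive $q$-th
roots of unity. Hence $\det(1-R_2(\sigma))$ is a uniformizer of the
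completion of $K$, and $V(\sigma)$ is unipotent but not trivial. By
Dickson's theorem the image of $V$ contains a conjugate of
$\SL_2(\FF_q)$, and so it contains $-1$.

\smallskip
\noindent\emph{Step 3: the character.}
Lemma~\ref{lemma:group} now applies to the image of $R_3$. It gives a
representation $W$ and a character $\chi$ of $\Gal_L$. Since
$\chi\equiv1\pmod\pi$, we have $\chi^q=1$. There is a primitive $q$-th
root of unity $\mu$ such that $R_3(\sigma)-\mu$ has rank one, so
\[
\chi(\sigma)\equiv\mu\not\equiv1\pmod{\pi^2}.
\]
Thus $\chi$ is ramified above $s$. At the primes dividing $C$, inertia
acts on $R_3$ through a group of order dividing $r$, so $\chi$ is
unramified there. Hence $\chi$ is unramified outside $qrAB$, and factors
through $\Gal(\Omega/L)$.

Let $w$ lie above a useful prime. Let $\tau$ lift a generator of tame
inertia at $w$, and put $E=\frac1r\sum_{j=0}^{r-1}\tau^j$. Then $R_3(E)$
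is the projection onto the line fixed by inertia. The idempotent $W(E)$
vanishes modulo $\pi$, so it is zero, while $\chi(E)=1$. Using Step 1 we
obtain
\[
J_0(\Frob_w)=\Tr R_3(E\Frob_w)\equiv\chi(\Frob_w)\pmod{\pi^2}.
\]
As $C$ is admissible, these Frobenius elements exhaust
$\Gal(\Omega/L)$. Both $\chi$ and $J_0\bmod\pi^2$ factor through this
group, so they are equal. But $\chi$ is ramified above $s$ and $J_0$ is
not. This contradiction proves the theorem.
\end{proof}

\begin{corollary}
Suppose that $M\mid B$, that $A$ is not a $q$-th power, and that $C$ is
admissible. Then there are only finitely many quadruples
$(\alpha,\beta,\gamma,m)$ such that $m\ge3$ and $(\alpha,\beta,\gamma)$
is a primitive solution of $Ax^q+By^m+Cz^r=0$.
\end{corollary}

\begin{proof}
A solution with $|\beta|\le1$ would give one for every odd exponent, so
there is none. By Theorem~\ref{thm:B}, the prime factors of $m$ are
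bounded. So $m$ is divisible by $4$ or by one of finitely many odd
primes. By \cite{DG}, there are then finitely many triples
$(\alpha,\beta^m,\gamma)$. Each comes from finitely many pairs
$(\beta,m)$, because $|\beta|>1$.
\end{proof}

\begin{remark}
The condition $M\mid B\beta^p$ was used only to apply
Theorem~\ref{thm:modularity} and to know that $AC$ is prime to $2qr$. If
both Frey motives are automorphic at every rational $u$, the same proof
gives Theorem~\ref{thm:B} with $M=1$ whenever $AC$ is prime to $2qr$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Allen} P.~B. Allen, \emph{Deformations of polarized automorphic
Galois representations and adjoint Selmer groups}, Duke Math. J. 165
(2016).

\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor,
\emph{Potential automorphy and change of weight}, Ann. of Math. 179
(2014).

\bibitem{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois
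representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem{BG} R.~Bellovin and T.~Gee, \emph{$G$-valued local deformation
rings and global lifts}, Algebra Number Theory 13 (2019).

\bibitem{BH} F.~Beukers and G.~Heckman, \emph{Monodromy for the
hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem{BCDF} N.~Billerey, I.~Chen, L.~Dieulefait and N.~Freitas,
\emph{A result on the equation $x^p+y^p=z^r$ using Frey abelian
varieties}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{BCDT} C.~Breuil, B.~Conrad, F.~Diamond and R.~Taylor, \emph{On
the modularity of elliptic curves over $\Q$: wild $3$-adic exercises},
J. Amer. Math. Soc. 14 (2001).

\bibitem{BD} C.~Breuil and F.~Diamond, \emph{Formes modulaires de
Hilbert modulo $p$ et valeurs d'extensions entre caract\`eres
galoisiens}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{Caraiani1} A.~Caraiani, \emph{Local-global compatibility and
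the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem{Caraiani2} A.~Caraiani, \emph{Monodromy and local-global
compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem{CKV} P.-J. Cazorla Garc\'ia, A.~Koutsianas and L.~Villagra
Torcomian, \emph{The generalized Fermat equation $Ax^2+By^r=Cz^p$ and
applications}, arXiv:2605.02632.

\bibitem{Darmon99} H.~Darmon, \emph{Modularity of fibres in rigid local
systems}, Ann. of Math. 149 (1999).

\bibitem{Darmon} H.~Darmon, \emph{Rigid local systems, Hilbert modular
forms, and Fermat's last theorem}, Duke Math. J. 102 (2000).

\bibitem{DG} H.~Darmon and A.~Granville, \emph{On the equations
$z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. 27 (1995).

\bibitem{EHK} J.~Ellenberg, C.~Hall and E.~Kowalski, \emph{Expander
graphs, gonality, and variation of Galois representations}, Duke Math.
J. 161 (2012).

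\bibitem{Faltings} G.~Faltings, \emph{Crystalline cohomology and
$p$-adic Galois-representations}, in Algebraic analysis, geometry, and
number theory, Johns Hopkins Univ. Press, 1989.

\bibitem{Fedorov} R.~Fedorov, \emph{Variations of Hodge structures for
hypergeometric differential operators and parabolic Higgs bundles}, Int.
Math. Res. Not. (2018).

\bibitem{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between
automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ec.
Norm. Sup\'er. 11 (1978).

\bibitem{Gluck} D.~Gluck, \emph{Sharper character value estimates for
groups of Lie type}, J. Algebra 174 (1995).

\bibitem{GP} F.~Golfieri Madriaga and A.~Pacetti, \emph{Hypergeometric
motives and the generalized Fermat equation}, with an appendix by
A.~Pacetti and F.~Rodriguez Villegas, arXiv:2412.08804.

\bibitem{GHT} R.~Guralnick, F.~Herzig and P.~H. Tiep, \emph{Adequate
subgroups and indecomposable modules}, J. Eur. Math. Soc. 19 (2017).

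\bibitem{Hartley} R.~W. Hartley, \emph{Determination of the ternary
collineation groups whose coefficients lie in the $GF(2^n)$}, Ann. of
Math. 27 (1925).

\bibitem{KatzESDE} N.~M. Katz, \emph{Exponential sums and differential
equations}, Ann. of Math. Stud. 124, 1990.

\bibitem{KatzRLS} N.~M. Katz, \emph{Rigid local systems}, Ann. of Math.
Stud. 139, 1996.

\bibitem{Kisin08} M.~Kisin, \emph{Potentially semi-stable deformation
rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem{Kisin09} M.~Kisin, \emph{Moduli of finite flat group schemes,
and modularity}, Ann. of Math. 170 (2009).

\bibitem{Lafforgue} L.~Lafforgue, \emph{Chtoucas de Drinfeld et
correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem{LTXZZ} Y.~Liu, Y.~Tian, L.~Xiao, W.~Zhang and X.~Zhu,
\emph{Deformation of rigid conjugate self-dual Galois representations},
Acta Math. Sin. (Engl. Ser.) 40 (2024).

\bibitem{Mitchell} H.~H. Mitchell, \emph{Determination of the ordinary
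and modular ternary linear groups}, Trans. Amer. Math. Soc. 12 (1911).

\bibitem{MPV} D.~Mocanu, A.~Pacetti and L.~Villagra Torcomian, \emph{On
modularity of totally real rank $2$ hypergeometric motives and Darmon's
program}, arXiv:2612.18507.

\bibitem{PV} A.~Pacetti and L.~Villagra Torcomian, \emph{On the
generalized Fermat equation of signature $(5,p,3)$}, preprint, 2025.

\bibitem{PT} S.~Patrikis and R.~Taylor, \emph{Automorphy and
irreducibility of some $l$-adic representations}, Compos. Math. 151
(2015).

\bibitem{Thorne} J.~A. Thorne, \emph{A $2$-adic automorphy lifting
theorem for unitary groups over CM fields}, Math. Z. 285 (2017).

\end{thebibliography}

\end{document}
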